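# On the Share Size of Perfect Secret Sharing Schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finding the shortest shares that realize a given access structure is a basic problem in secret sharing. The standard lower bounds use only the joint entropies of the secret and the shares, and they remain valid when small errors and leaks are allowed. A perfect scheme, however, must satisfy exact identities between probabilities. It has been open whether this exactness forces longer shares. This paper shows that auxiliary random variables and a few erasures turn entropy conditions into exact identities. As a result, the perfect, statistical and almost entropic information ratios of every access structure are equal. Moreover, a statistical scheme for one bit among $n$ parties can be made perfect with shares longer by a factor $O(n^2\log n)$. We also settle the duality problem for perfect schemes. There is an access structure on 126 parties with information ratio $1$ whose dual has information ratio at least $276/275$.

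## I. Introduction

A secret sharing scheme distributes a secret so that qualified sets of parties can recover it and other sets learn nothing [1], [2]. The central question is how long the shares must be. The usual converse treats the secret and the shares as random variables and applies information inequalities to their entropy function [3].

Such a converse cannot distinguish zero leakage from negligible leakage. Perfect privacy requires each unqualified set to see exactly the same distribution under every secret. These requirements overlap, so changing the distribution to satisfy one set usually disturbs another. This raises the question: *if the entropies of some random variables are nearly those of a secret sharing scheme, is there a perfect scheme with shares of about the same size?*

Thakor, Chan and Grant [4] met a similar obstacle in networks with correlated sources, where the entropy function does not determine the source distribution. Their remedy is to adjoin auxiliary random variables, in particular indicators of subsets of the sample space, whose entropies do determine the probabilities. We choose indicator and partition variables so that entropy bounds become bounds on individual probabilities. A new correction step, based on erasures, then makes the probabilities exactly equal. We obtain three results.

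1. Perfect schemes achieve every tuple of share rates allowed by the almost entropic outer bound (Theorem 5).
2. For a one-bit secret, the optimal perfect and statistical share sizes differ by a factor at most $O(n^2\log n)$ (Theorem 6).
3. The optimal information ratio of perfect schemes is not invariant under duality (Theorem 7).

### Organization

Section II defines the model and reviews earlier work. In Section III, we construct auxiliary random variables that give a scheme with small pointwise leakage. In Section IV, we remove this leakage. Section V combines the two steps to prove the first two results. Section VI treats duality, starting from three bits and the indicators of four atoms.

## II. Background

Let $\mathcal N=\{1,\dots,n\}$, $n\ge2$, be the set of parties. An *access structure* $\mathcal A$ is a family of subsets of $\mathcal N$ that is closed under supersets, contains $\mathcal N$ and does not contain $\emptyset$. Its members are *qualified*. The family of the remaining, *unqualified*, sets is denoted by $\mathcal U$.

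All alphabets are finite, logarithms are to base 2, and $h_b$ is the binary entropy function. We write $\pi_T\mu$ for the marginal of a measure $\mu$ on the shares of the parties in $T$.

**Definition 1 (Scheme).** A scheme consists of a secret set $\mathcal S$ with $|\mathcal S|\ge2$, share sets $\mathcal Y_i$, and a distribution $P_s$ on $\prod_i\mathcal Y_i$ for each $s\in\mathcal S$.

- It is *correct* if, for each $A\in\mathcal A$, the distributions $\pi_AP_s$ have disjoint supports.
- It is *perfect* if it is correct and $\pi_TP_s=\pi_TP_{s'}$ for all $T\in\mathcal U$ and all $s,s'$.
- It is *$\epsilon$-statistical* if each qualified set can recover every $s$ with error probability at most $\epsilon$, and $\pi_TP_s$, $\pi_TP_{s'}$ are within total variation distance $\epsilon$ for all $T\in\mathcal U$ and all $s,s'$.

Its *share size* is $\max_i\log|\mathcal Y_i|$.

**Definition 2 (Rate regions).** Let $\mathcal R_{\rm perf}$ be the closure of the set of tuples $(r_i)$ such that some perfect scheme has $\log|\mathcal Y_i|\le r_i\log|\mathcal S|$ for all $i$. Let $\mathcal R_{\rm stat}$ be the intersection over $\epsilon>0$ of the corresponding regions for $\epsilon$-statistical schemes. The *information ratio* $\sigma(\mathcal A)$ is the minimum of $\max_ir_i$ over $\mathcal R_{\rm perf}$.

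### A. Geometric Bounds

Let $\overline{\Gamma^*}$ be the closure of the set of entropy functions on a given index set. It is a convex cone [5], and its members are called *almost entropic*. We write $h(S|T)=h(S\cup T)-h(T)$ and give the secret the index $0$.

**Definition 3.** Let $\mathcal R(\overline{\Gamma^*})$ be the set of tuples $(r_i)$ for which some $h\in\overline{\Gamma^*}$ on $\{0\}\cup\mathcal N$ satisfies
$$h(0|A)=0\ \ (A\in\mathcal A),\qquad h(0|T)=1\ \ (T\in\mathcal U),\qquad h(i)\le r_i\ \ (i\in\mathcal N).\tag{1}$$

For random variables $Y_0,\dots,Y_n$, define the *gap*
$$\gamma=\min_{T\in\mathcal U}H(Y_0|Y_T)-\max_{A\in\mathcal A}H(Y_0|Y_A).\tag{2}$$

The following standard fact shows that $\mathcal R(\overline{\Gamma^*})$ is an outer bound.

**Proposition 1.** An $\epsilon$-statistical scheme with $\epsilon\le1/2$ and a uniform secret $Y_0$ has gap at least $(1-2\epsilon-2h_b(\epsilon))\log|\mathcal S|$. Moreover,
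$$\mathcal R_{\rm perf}\subseteq\mathcal R_{\rm stat}\subseteq\mathcal R(\overline{\Gamma^*}).\tag{3}$$

*Proof.* Let $d=(\epsilon+h_b(\epsilon))\log|\mathcal S|$. Fano's inequality gives $H(Y_0|Y_A)\le d$ for $A\in\mathcal A$.

For $T\in\mathcal U$, the law of $(Y_0,Y_T)$ is within distance $\epsilon$ of the product of its marginals. Hence there is a uniform $Y_0'$, independent of $Y_T$, with $\Pr(Y_0'\ne Y_0)\le\epsilon$. Therefore
$$\log|\mathcal S|=H(Y_0'|Y_T)\le H(Y_0|Y_T)+d.$$
This proves the first claim.

For a tuple in $\mathcal R_{\rm stat}$, divide the entropy functions of the corresponding schemes by $\log|\mathcal S|$ and let $\epsilon\to0$. They form a bounded sequence in $\overline{\Gamma^*}$, and any limit point satisfies (1). ∎

We will use two published results, both only in Section VI.

**Theorem 1 (Matúš [6]).** If $h\in\overline{\Gamma^*}$, then the function $X\mapsto\min_{Z\subseteq X}\big(h(Z)+|X\setminus Z|\big)$ is also in $\overline{\Gamma^*}$.

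**Theorem 2 (Makarychev et al. [7]).** Any five random variables, denoted by their indices, satisfy
$$I(2;3)\le I(2;3|4)+I(2;3|5)+I(4;5)+I(2;3|1)+I(1;2|3)+I(1;3|2).$$

In terms of joint entropies, this reads
$$\begin{aligned}&2h(12)+2h(13)+3h(23)+h(24)+h(34)+h(25)+h(35)\\&\qquad\ge3h(123)+h(234)+h(235)+h(45)+h(1)+2h(2)+2h(3).\end{aligned}\tag{4}$$
By averaging and continuity, (4) also holds for $h(\cdot|0)$ whenever $h$ is almost entropic.

### B. Relaxed Schemes

Kaced [8] studied schemes with small leaks and their relation to perfect ones. The closest result to Theorem 5 is due to Jafari and Khazaei [9]. They showed that the usual relaxations, from statistical security down to a positive gap, all give the same information ratio. They obtained equality with the perfect ratio within the class of linear schemes. For general schemes, whether the first inclusion in (3) is strict remained open.

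For short secrets, Beimel and Ishai [10] and Vaikuntanathan and Vasudevan [11] gave statistical schemes of polynomial share size for access structures related to quadratic residuosity and other problems in statistical zero knowledge. To our knowledge, no general conversion of statistical schemes into perfect schemes of polynomially related size was known.

### C. Duality

The *dual* of $\mathcal A$ is $\mathcal A^\perp=\{X:\mathcal N\setminus X\notin\mathcal A\}$. A linear scheme for $\mathcal A$ gives one for $\mathcal A^\perp$ with the same share sizes [12]. Whether $\sigma(\mathcal A)=\sigma(\mathcal A^\perp)$ always holds is a long-standing problem [13].

Kaced [14] used (4) to show that $\overline{\Gamma^*}$ is not closed under polymatroid duality. Building on this, Csirmaz [13] found an access structure on 174 parties whose almost entropic ratio differs from that of its dual. His scheme has negligible but nonzero errors, so the problem for perfect schemes remained open.

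## III. Probability Bounds Using Auxiliary Random Variables

In this section, we pass from a gap to a scheme whose leakage is small for every individual share value.

**Definition 4 (Balanced scheme).** A scheme is *$\epsilon$-balanced* if it is correct and $\pi_TP_s\le e^\epsilon\,\pi_TP_{s'}$ pointwise, for all $T\in\mathcal U$ and all $s,s'$.

Let $P$ be the distribution of random variables $X,Y_1,\dots,Y_n$. Throughout the section, $\mathcal G$ is a set of outcomes of positive probability, with $P(\mathcal G)\ge1/2$, such that every $(x,y)\in\mathcal G$ satisfies
$$P(x|y_A)\ge2^{-\alpha}\ \ (A\in\mathcal A),\qquad P(x|y_T)\le2^{-\beta}\ \ (T\in\mathcal U).\tag{5}$$
Let $\mathcal Y_i$ be the set of values of $Y_i$ on $\mathcal G$, and put $L=\sum_i\log|\mathcal Y_i|$.

We construct two auxiliary random variables of the kind used in [4]. The first is the indicator of an event, on which we condition. The second is a partition of the alphabet of $X$, which becomes the secret. Both are selected by random binning and balanced colouring arguments familiar from secret key agreement [15].

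### A. An Indicator Variable

**Proposition 2.** There is a nonempty $\mathcal G'\subseteq\mathcal G$ such that $P'=P(\cdot|\mathcal G')$ has the following properties.

1. $X$ is a function of $Y_A$ for every $A\in\mathcal A$.
2. $P'(x|y_T)\le2^{-\kappa}$ for all $T\in\mathcal U$, all $x$, and all $y_T$ with $P'(y_T)>0$, where $\kappa=\beta-\alpha-2n-4$.

*Proof.* Call $x'\ne x$ a *rival* of $(x,y)\in\mathcal G$ if $P(x'|y_A)\ge2^{-\alpha}$ for some $A\in\mathcal A$. Each outcome has at most $2^{n+\alpha}$ rivals.

Select each value of $X$ independently with probability $p=2^{-\alpha-n-2}$. Retain $(x,y)\in\mathcal G$ if $x$ is selected and none of its rivals is. Each outcome is retained with probability at least $3p/4$. Hence some selection retains a set of $P$-probability at least $3p/8$.

Suppose two retained outcomes have the same $y_A$ and different values $x,x'$. By (5), $x'$ is then a selected rival of the first outcome, which is impossible. So property 1 holds on the retained set and on all its subsets.

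Call the events $\{Y_T=y_T\}$, $T\in\mathcal U$, *cells*, and put $\theta=2^{-\alpha-2n-4}$. As long as some cell $C$ meets the current set in positive probability smaller than $\theta P(C)$, delete that intersection. Each cell is treated at most once, so the total probability deleted is at most $2^n\theta=p/4$. The final set $\mathcal G'$ is therefore nonempty.

If $P'(x,y_T)>0$, then (5) applies to $(x,y_T)$, and the cell of $y_T$ keeps at least a fraction $\theta$ of its probability. Thus
$$P'(x|y_T)\le\frac{P(x,y_T)}{\theta P(y_T)}\le\frac{2^{-\beta}}{\theta}=2^{-\kappa}.\qquad∎$$

### B. A Partition Variable

**Theorem 3.** Let $0<\epsilon\le1$ and let $M\ge2$ be an integer. If
$$\beta-\alpha\ge\log M+2n+2\log\frac1\epsilon+\log(\log M+n+L+1)+11,\tag{6}$$
then there is an $\epsilon$-balanced scheme with $M$ secrets and share sets $\mathcal Y_i$.

*Proof.* Take $P'$ from Proposition 2 and put $\eta=\epsilon/5$. Give each value $x$ an independent uniform label $\phi(x)\in\{1,\dots,M\}$.

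Fix $s$, $T\in\mathcal U$ and $y_T$ with $P'(y_T)>0$. The quantity $P'(\phi(X)=s\,|\,y_T)$ has mean $1/M$ and is a sum of independent terms in $[0,2^{-\kappa}]$. By the Chernoff bound, the inequalities
$$\frac{1-\eta}M\le P'(\phi(X)=s\,|\,y_T)\le\frac{1+\eta}M\tag{7}$$
fail with probability at most $2\exp(-\eta^22^\kappa/(3M))$.

There are at most $M2^{n+L}$ triples $(s,T,y_T)$, and (6) gives
$$\frac{\eta^22^\kappa}{3M}>\log M+n+L+1.$$
Hence some $\phi$ satisfies (7) for all triples, including those with $T=\emptyset$.

Let $P_s$ be the law of $(Y_1,\dots,Y_n)$ under $P'$ given $\phi(X)=s$. The scheme is correct by property 1. By Bayes' rule and (7),
$$\pi_TP_s\le\Big(\frac{1+\eta}{1-\eta}\Big)^2\pi_TP_{s'}\le e^\epsilon\,\pi_TP_{s'}.\qquad∎$$

## IV. Exact Privacy Using Erasures

We now run a balanced scheme $B$ times and let each party lose at most one of its $B$ shares. An outer code repairs the loss. We then adjust the joint probabilities slightly, without enlarging the support, so that all unqualified marginals agree exactly.

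Correcting approximate marginals by a small signed measure is a known technique, for example for $k$-wise independence [16]. Our expansion into differences is of Hoeffding–Efron–Stein type [17]. The difficulty here is that the correction must stay on outcomes that decode to the right secret.

### Notations

An *array* has an entry $y_{ij}\in\mathcal Y_i\cup\{*\}$ for each party $i$ and each column $j\in\{1,\dots,B\}$. The symbol $*$ denotes an erasure, and party $i$ holds row $i$. We work with real signed measures on arrays. Absolute values and inequalities of measures are pointwise. A measure is *plain* if it is supported on arrays without erasures.

Let $E_{ij}$ be the linear operator on measures induced by setting entry $(i,j)$ to $*$, and let
$$D_{ij}=I-E_{ij}.$$
These operators commute.

A *pattern* $f$ is a set of positions with at most one position in each row. Its set of rows is $\mathrm{row}(f)$. We write $E_f$ and $D_f$ for the products of $E_{ij}$ and $D_{ij}$ over $(i,j)\in f$. Expanding the product gives
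$$|D_f\mu|\le\sum_{f'\subseteq f}E_{f'}|\mu|.\tag{8}$$

Fix a plain probability distribution $P$ with independent columns. For $U\subseteq\mathcal N$, put
$$R_U=\sum_{f:\ \mathrm{row}(f)\cap U=\emptyset}E_fP.$$

Let $F_{U,j}$ be the operator on plain measures that redraws the entries $(i,j)$, $i\notin U$, and keeps all other entries. The redraw uses the conditional law under $P$ given the entries $(i,j)$, $i\in U$. If the conditioning value has probability zero, it uses any fixed law without erasures. Operators for different columns commute, and $F_{U,j}P=P$.

### A. Two Parties

**Example 1.** Suppose there are two parties and both are needed. Let $P$ be the law of the array under the actual secret, and let $P^0$ be its law under a reference secret. We want to reproduce the two row marginals of $\nu=P^0-P$ by a small measure that decodes to the actual secret.

Replace the columns of $P^0$ by those of $P$ one at a time. This writes $\nu=\sum_j\nu_j$, where summing $\nu_j$ over column $j$ gives zero. Hence $\pi_i\nu_j=D_{ij}\pi_i\nu_j$.

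Extend $\pi_i\nu_j$ to the other row using the conditional law under $P$, and call the result $\mu_{ij}$. For a balanced scheme, $|\mu_{ij}|$ is at most a small multiple of $P$. The measure $D_{ij}\mu_{ij}$ has the desired marginal on row $i$ and zero marginal on the other row. So $\sum_{i,j}D_{ij}\mu_{ij}$ has the same row marginals as $\nu$, and it uses at most one erasure.

### B. Construction of the Correction

**Proposition 3 (Property 1: Invisibility).** If $\mathrm{row}(f)\not\subseteq T$, then $\pi_TD_f\mu=0$. If $\mathrm{row}(f)\subseteq T$, then $\pi_TD_f\mu$ depends only on $\pi_T\mu$.

*Proof.* For $i\notin T$ we have $\pi_TE_{ij}=\pi_T$. For $i\in T$, erasing $(i,j)$ commutes with taking the marginal. ∎

**Proposition 4 (Property 2: Redrawing).** Let $\mu$ be plain, and write $U^c=\mathcal N\setminus U$.

1. $E_{U^c\times\{j\}}(I-F_{U,j})\mu=0$.
2. If $T\supseteq U$ and $|\pi_T\mu|\le c\,\pi_TP$, then $|\pi_TF_{U,j}\mu|\le c\,\pi_TP$.
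3. If $|\pi_U\mu|\le c\,\pi_UP$, then $|F_{U,1}\cdots F_{U,B}\,\mu|\le cP$.

*Proof.* The first claim holds because the erased entries are exactly those that are redrawn.

For the second, the redraw reads only rows in $U\subseteq T$. It therefore induces a stochastic kernel on the rows in $T$. This kernel preserves inequalities and fixes $\pi_TP$.

For the third, the measure $F_{U,1}\cdots F_{U,B}\,\mu$ is obtained from $\pi_U\mu$ by a stochastic kernel. Since the columns of $P$ are independent, this kernel maps $\pi_UP$ to $P$. ∎

The next property is the main step. Put $\Lambda=5Bn$.

**Proposition 5 (Property 3: Lifting).** Let $U\subseteq\mathcal N$. Let $\nu$ be plain, with $|\pi_T\nu|\le c\,\pi_TP$ for every unqualified $T\supseteq U$. Then there is a signed measure $Z$ such that
$$\pi_TZ=\pi_T\nu\quad\text{for every unqualified }T\supseteq U,\tag{9}$$
$$|Z|\le c\,\Lambda^{n-|U|}R_U.\tag{10}$$

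*Proof.* We use induction on $k=n-|U|$. If $U$ is qualified, then (9) is vacuous and we take $Z=0$. This covers $k=0$.

Suppose $U$ is unqualified. Define the plain measures
$$\nu_0=F_{U,1}\cdots F_{U,B}\,\nu,\qquad\nu_j=(I-F_{U,j})F_{U,1}\cdots F_{U,j-1}\,\nu\quad(1\le j\le B).$$
Their sum is $\nu$. By Proposition 4, $|\nu_0|\le cP$. Also $|\pi_T\nu_j|\le2c\,\pi_TP$ for $j\ge1$ and every unqualified $T\supseteq U$.

For $j\ge1$, the first part of Proposition 4 gives $\prod_{i\notin U}(I-D_{ij})\,\nu_j=0$. Expanding this product, we obtain
$$\nu=\nu_0+\sum_{j=1}^B\ \sum_{\emptyset\ne W\subseteq U^c}(-1)^{|W|+1}D_{W\times\{j\}}\,\nu_j.\tag{11}$$
Apply the induction hypothesis to $\nu_j$, the set $U\cup W$ and the constant $2c$. Call the resulting measure $Z_{j,W}$, and define
$$Z=\nu_0+\sum_{j=1}^B\ \sum_{\emptyset\ne W\subseteq U^c}(-1)^{|W|+1}D_{W\times\{j\}}\,Z_{j,W}.\tag{12}$$

To prove (9), fix an unqualified $T\supseteq U$ and compare (11) with (12) term by term. If $W\not\subseteq T$, both terms have zero marginal on $T$ by Proposition 3. If $W\subseteq T$, then $T\supseteq U\cup W$, so $\pi_TZ_{j,W}=\pi_T\nu_j$. The two terms then have the same marginal, again by Proposition 3.

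To prove (10), note that (8) gives
$$|D_{W\times\{j\}}Z_{j,W}|\le2c\,\Lambda^{k-|W|}\sum_{W'\subseteq W}E_{W'\times\{j\}}R_{U\cup W}\le2c\,\Lambda^{k-|W|}R_U.$$
The last inequality holds because the patterns in $R_{U\cup W}$ avoid the rows in $W$. Adding the positions $W'\times\{j\}$ to them therefore gives distinct patterns, all of which avoid $U$.

Since $P\le R_U$, it remains to add up the constants. Using $(1+1/\Lambda)^k-1\le2k/\Lambda$, we get
$$1+2B\sum_{w=1}^k\binom kw\Lambda^{k-w}\le1+4Bk\Lambda^{k-1}\le\Lambda^k.\qquad∎$$

### C. Perfect Schemes from Balanced Schemes

**Theorem 4.** Let $B>n$ and $\epsilon\le(3B)^{-4n}$. Suppose there is an $\epsilon$-balanced scheme with secret set $\mathcal S$ and share sets $\mathcal Y_i$. Let $\mathcal K\subseteq\mathcal S^B$ be a code with at least two words and minimum Hamming distance greater than $n$. Then there is a perfect scheme with secret set $\mathcal K$ in which party $i$ has at most $(B+1)|\mathcal Y_i|^B$ possible shares.

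*Proof.* For $\mathbf s\in\mathcal K$, let $P_{\mathbf s}$ be the law of the array whose columns are independent with laws $P_{s_1},\dots,P_{s_B}$. Fix a reference word $\mathbf s^0\in\mathcal K$. Given $\mathbf s$, put
$$P=P_{\mathbf s},\qquad\nu=P_{\mathbf s^0}-P_{\mathbf s}.$$
Since the scheme is balanced, $|\pi_T\nu|\le c\,\pi_TP$ for all $T\in\mathcal U$, where $c=e^{B\epsilon}-1\le2B\epsilon$. For each $U\subseteq\mathcal N$, let $Z_U$ be the measure given by Proposition 5.

Let $\mathsf E$ be the sum of $E_f$ over all $(B+1)^n$ patterns, so that $\mathsf EP=R_\emptyset$. Then
$$\mathsf E=\prod_{i=1}^n\Big((B+1)I-\sum_jD_{ij}\Big)=\sum_fa_fD_f,$$
where $a_f=(-1)^{|f|}(B+1)^{n-|f|}$ and $\sum_f|a_f|=(2B+1)^n$. Define
$$Z=\sum_fa_fD_fZ_{\mathrm{row}(f)},\qquad Q_{\mathbf s}=\frac{\mathsf EP+Z}{(B+1)^n}.$$

*Privacy.* Let $T\in\mathcal U$. By Proposition 3 and (9), $\pi_TD_fZ_{\mathrm{row}(f)}=\pi_TD_f\nu$ for every $f$. Hence $\pi_TZ=\pi_T\mathsf E\nu$, and
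$$\pi_TQ_{\mathbf s}=(B+1)^{-n}\,\pi_T\mathsf EP_{\mathbf s^0}.$$
The right side does not depend on $\mathbf s$. Taking $T=\emptyset$ also shows that $Q_{\mathbf s}$ has total mass one.

*Nonnegativity.* The patterns in $R_{\mathrm{row}(f)}$ avoid the rows of $f$. So, as in Proposition 5, (8) and (10) give $|D_fZ_{\mathrm{row}(f)}|\le c\Lambda^n\,\mathsf EP$. Therefore
$$|Z|\le2B\epsilon\,(5Bn)^n(2B+1)^n\,\mathsf EP\le\epsilon\,(30B^4)^n\,\mathsf EP\le\mathsf EP.$$
Thus $Q_{\mathbf s}$ is a probability distribution, and its support lies in that of $\mathsf EP_{\mathbf s}$.

*Correctness.* Every array in this support comes from an array in the support of $P_{\mathbf s}$ by erasing at most one entry per row. A qualified set therefore sees at least $B-n$ columns without an erasure. It recovers $s_j$ in each of them, and these symbols determine the word $\mathbf s\in\mathcal K$.

Finally, a row with at most one erasure has at most $|\mathcal Y_i|^B+B|\mathcal Y_i|^{B-1}$ possible values. ∎

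## V. Tightness of the Outer Bound

### A. Long Secrets

**Theorem 5.** If $Y_0,\dots,Y_n$ have gap $\gamma>0$, then $(H(Y_i)/\gamma,\ i\in\mathcal N)\in\mathcal R_{\rm perf}$. Consequently, for every access structure,
$$\mathcal R_{\rm perf}=\mathcal R_{\rm stat}=\mathcal R(\overline{\Gamma^*}).$$

*Proof.* Let $b$ and $a$ be the minimum and the maximum in (2), so that $\gamma=b-a$. Fix $B>n$, $\epsilon=(3B)^{-4n}$ and $0<\delta<\gamma/3$. Take $m$ independent copies of the variables and put $X=Y_0^m$.

Let $\mathcal G$ be the set of outcomes that satisfy (5) with $\alpha=m(a+\delta)$ and $\beta=m(b-\delta)$, and also satisfy $P(y_i)\ge2^{-m(H(Y_i)+\delta)}$ for every $i$. By the law of large numbers, $P(\mathcal G)\ge1/2$ for large $m$. On $\mathcal G$, party $i$ has at most $2^{m(H(Y_i)+\delta)}$ values.

Put $M=2^{\lfloor m(\gamma-3\delta)\rfloor}$. Then $\beta-\alpha-\log M\ge m\delta$, while the other terms of (6) are $O(\log m)$. So Theorem 3 gives an $\epsilon$-balanced scheme with $M$ secrets for large $m$.

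Apply Theorem 4 with a Reed–Solomon code of length $B$ and dimension $B-n$ over the field with $M$ elements. In the resulting perfect scheme, the ratio for party $i$ is at most
$$\frac{Bm(H(Y_i)+\delta)+\log(B+1)}{(B-n)\lfloor m(\gamma-3\delta)\rfloor}.$$
Letting $m\to\infty$, then $\delta\to0$ and $B\to\infty$, proves the first claim.

If $h\in\overline{\Gamma^*}$ satisfies (1), it is a limit of entropy functions whose gaps tend to $1$. Since $\mathcal R_{\rm perf}$ is closed, it contains $(h(i),\ i\in\mathcal N)$ and every larger tuple. Together with (3), this completes the proof. ∎

**Remark.** Some authors measure a perfect scheme by $H(Y_i)/H(Y_0)$ and allow nonuniform secrets. The resulting region lies between $\mathcal R_{\rm perf}$ and $\mathcal R(\overline{\Gamma^*})$, so it is the same.

### B. One-Bit Secrets

Theorem 4 needs only $\log(1/\epsilon)=O(n\log n)$ when $B=n+1$. This makes the construction polynomial in size.

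**Theorem 6.** Suppose $Y_0$ is binary, $Y_0,\dots,Y_n$ have gap $\gamma>0$, and each $Y_i$ takes at most $2^\ell$ values, where $\ell\ge1$. Then there is a perfect scheme for one bit with share size
$$O\big(\ell\,n^2\log n/\gamma^2\big),$$
where the implied constant is absolute. In particular, a $1/20$-statistical scheme for one bit with share size $\ell$ yields a perfect scheme with share size $O(\ell n^2\log n)$.

*Proof.* Sharing the bit additively within each qualified set gives share size at most $2^n$. So we may assume $\ell\le2^n$.

For $S\subseteq\mathcal N$, let $V=-\ln P(Y_0|Y_S)$. Then $V\ge0$ and $\mathbb Ee^V\le2$. We have $v^2e^{v/2}\le3e^v$ for $v\ge0$. Taylor's theorem therefore gives, for $|t|\le1/2$,
$$\mathbb Ee^{tV}\le1+t\,\mathbb EV+3t^2\le\exp(t\,\mathbb EV+3t^2).$$
Take $m$ independent copies and apply Markov's inequality with $t=\pm(\gamma\ln2)/24$. It follows that $-\frac1m\log P(Y_0^m|Y_S^m)$ differs from $H(Y_0|Y_S)$ by more than $\gamma/4$ with probability at most $2e^{-m\gamma^2/400}$.

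Let $m=\lceil Cn\log n/\gamma^2\rceil$ for a large absolute constant $C$. By a union bound over $S$, (5) holds with probability at least $1/2$ for suitable $\alpha,\beta$ with $\beta-\alpha=m\gamma/2$.

Put $M=2$, $B=n+1$ and $\epsilon=(3B)^{-4n}$. Since $L\le mn2^n$, the right side of (6) is $O(n\log n)+\log m$. Hence (6) holds when $C$ is large enough. Theorem 3, followed by Theorem 4 with the repetition code, gives a perfect scheme with share size at most $(n+1)m\ell+\log(n+2)$.

The last claim follows from Proposition 1, which gives $\gamma>0.3$ at error $1/20$. ∎

Thus a family of access structures has perfect schemes of polynomial share size if and only if it has statistical schemes of polynomial share size. In particular, this applies to the access structures of [10], [11]. The theorem concerns share size only. It does not provide an efficient dealer.

## VI. Dual Access Structures

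Theorem 5, combined with the example of Csirmaz [13], already shows that $\sigma$ is not invariant under duality. In this section, we give a smaller example with an explicit difference. As in [13], [14], we expand a polymatroid into a matroid and apply (4) to its dual. The starting distribution is built from atom indicators, which also appear in [4].

### A. Auxiliary Random Variables from Atoms

**Example 2.** Let $X_1,X_2,X_3$ be independent uniform bits. Let $X_4$ be the pair of indicators of the atoms $001$ and $100$. Let $X_5$ be the pair of indicators of the atoms $010$ and $111$. Put $\lambda=h_b(1/4)=0.811\ldots$

Counting atoms gives the entropy function $h$ in the table below. The table also defines an integer function $g$, with $g(\emptyset)=0$.

| $S$ | $h(S)$ | $g(S)$ |
|---|---|---|
| $1,\ 3$ | $1$ | $24$ |
| $2$ | $1$ | $26$ |
| $4,\ 5$ | $\lambda+1/4$ | $26$ |
| $12,\ 13,\ 23,\ 45$ | $2$ | $46$ |
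| $14,\ 15,\ 34,\ 35$ | $\lambda+1$ | $42$ |
| $24,\ 25$ | $7/4$ | $41$ |
| triples other than $123$ | $5/2$ | $56$ |
| $123$ and sets of size at least $4$ | $3$ | $66$ |

**Proposition 6.** The function $g$ is almost entropic.

*Proof.* Let $u_A(S)$ be $1$ if $S$ meets $A$ and $0$ otherwise. This is the entropy function of one bit copied to the members of $A$. Put
$$w=2u_{12345}+u_{235}+u_{125}+u_{234}+u_{124},\qquad w'=u_{1235}+u_{1234}+2u_{2345}+2u_{1245}.$$
The function $w$ equals $4$ on $1,3,4,5$. It equals $5$ on $14,15,34,35$, and $6$ on every other nonempty set. The difference $w'-w$ equals $1$ on the six sets whose entry for $h$ involves $\lambda$, and $0$ elsewhere.

With $x=17-20\lambda\in(0,1)$, the table now gives
$$g=20h+xw'+(1-x)w.$$
Since $\overline{\Gamma^*}$ is a convex cone, $g\in\overline{\Gamma^*}$. ∎

### B. The Access Structure

Let $\mathcal N$ be the disjoint union of classes $\mathcal N_1,\dots,\mathcal N_5$ with $|\mathcal N_i|=g(i)$, so that $n=126$. Write $\mathcal N_S=\bigcup_{i\in S}\mathcal N_i$ and define
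$$\rho(X)=\min_{S\subseteq\{1,\dots,5\}}\big(g(S)+|X\setminus\mathcal N_S|\big).$$
This is the rank function of a matroid $\mathsf M$, the free expansion of $g$. It has no loops, and $\rho(\mathcal N_S)=g(S)$. The dual matroid $\mathsf M^*$ has rank function $\rho^*$ with
$$\rho^*(\mathcal N_S)=|\mathcal N_S|+g(S^c)-66.\tag{13}$$

Let $\mathcal A=\{X:\rho(X)=66\}$ be the family of spanning sets of $\mathsf M$. Then $\mathcal A^\perp$ is the family of dependent sets of $\mathsf M^*$.

The next proposition is a quantitative form of an argument of Brickell and Davenport [18].

**Proposition 7.** Suppose $h\in\overline{\Gamma^*}$ satisfies (1) for $\mathcal A^\perp$ with all $r_i=1+\theta$. Then, for every $X\subseteq\mathcal N$,
$$\rho^*(X)\le h(X|0)\le\rho^*(X)+\theta|X|.$$

*Proof.* Independence, bases and circuits refer to $\mathsf M^*$. Let $J_0$ be a maximal independent subset of $X$.

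Each $e\in X\setminus J_0$ lies in a circuit $C\subseteq J_0+e$. The set $C$ is qualified and $C-e$ is not. Hence
$$h(e\,|\,C-e,0)=h(e\,|\,C-e)+h(0|C)-h(0\,|\,C-e)\le\theta.$$
The chain rule gives $h(X|0)\le(1+\theta)|J_0|+\theta|X\setminus J_0|$, which is the upper bound.

For the lower bound, extend $J_0$ to a basis $J$ and let $j\in J$. Since $\mathsf M$ has no loops, $j$ is not a coloop of $\mathsf M^*$. So $J-j+e$ is a basis for some $e\notin J$. This set is unqualified, while $J+e$ is qualified. Therefore
$$h(j\,|\,J-j)\ge h(j\,|\,J-j+e)\ge h(0\,|\,J-j+e)-h(0\,|\,J+e)=1.$$
It follows that $h(J_0)\ge|J_0|$. As $J_0$ is unqualified, $h(X|0)\ge h(J_0|0)=h(J_0)\ge\rho^*(X)$. ∎

**Theorem 7.** This access structure satisfies
$$\sigma(\mathcal A)=1\qquad\text{and}\qquad\sigma(\mathcal A^\perp)\ge\frac{276}{275}.$$

*Proof.* Start from $g$. Give each member of $\mathcal N_i$ a copy of the $i$-th variable, and give the index $0$ a copy of all five. The resulting function on $\{0\}\cup\mathcal N$ is almost entropic by Proposition 6.

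Theorem 1 turns it into an almost entropic function that equals $\rho(X)$ on $X\subseteq\mathcal N$ and $\min(66,\rho(X)+1)$ on $X\cup\{0\}$. This function satisfies (1) for $\mathcal A$ with all $r_i=1$. By Theorem 5, $\sigma(\mathcal A)\le1$. Equality holds because some party turns an unqualified set into a qualified one, and (1) forces $h(i)\ge1$ for that party.

Now write $\sigma(\mathcal A^\perp)=1+\theta$. By (3), some $h$ satisfies the hypothesis of Proposition 7.

Substitute (13) into the left side of (4) minus its right side. The terms $|\mathcal N_S|$ cancel, because each index has the same total weight on both sides. The constants cancel, because the coefficients on each side sum to $11$. The value is therefore
$$11\cdot56-(3\cdot46+2\cdot42+6\cdot66)=-2.$$
The sizes $|\mathcal N_S|$ on the left side of (4), weighted by their coefficients, sum to
$$2\cdot50+2\cdot48+3\cdot50+52+50+52+50=550.$$
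Apply (4) to the function $S\mapsto h(\mathcal N_S|0)$. Use the upper bound of Proposition 7 on the left and the lower bound on the right. This gives $0\le-2+550\,\theta$, so $\theta\ge1/275$. ∎

## VII. Conclusion

We have shown that the entropy function determines the optimal share rates of perfect secret sharing. For every access structure,
$$\mathcal R_{\rm perf}=\mathcal R_{\rm stat}=\mathcal R(\overline{\Gamma^*}).$$
Hence every lower bound on the information ratio follows from information inequalities, and every almost entropic construction yields perfect schemes. For one-bit secrets, exact privacy and exact reconstruction cost only a polynomial factor in share size. The information ratio of perfect schemes can change under duality.

Two questions remain. Our dealer samples from a distribution that we do not know how to compute efficiently, and it would be useful to have a conversion that preserves efficient sharing. Also, the ratio $1$ in Theorem 7 is an infimum. The theorem does not decide whether the dual of an ideal access structure, one that attains ratio $1$, must be ideal.

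## References

[1] A. Shamir, "How to share a secret," *Commun. ACM*, vol. 22, 1979.

[2] M. Ito, A. Saito, and T. Nishizeki, "Secret sharing scheme realizing general access structure," in *Proc. IEEE Globecom*, 1987.

[3] L. Csirmaz, "The size of a share must be large," *J. Cryptology*, vol. 10, 1997.

[4] S. Thakor, T. Chan, and A. Grant, "On the capacity of networks with correlated sources," arXiv:1309.1517, 2013. See also arXiv:1607.02822.

[5] Z. Zhang and R. W. Yeung, "A non-Shannon-type conditional inequality of information quantities," *IEEE Trans. Inform. Theory*, vol. 43, 1997.

[6] F. Matúš, "Two constructions on limits of entropy functions," *IEEE Trans. Inform. Theory*, vol. 53, 2007.

[7] K. Makarychev, Y. Makarychev, A. Romashchenko, and N. Vereshchagin, "A new class of non-Shannon-type inequalities for entropies," *Commun. Inf. Syst.*, vol. 2, 2002.

[8] T. Kaced, "Almost-perfect secret sharing," in *Proc. IEEE ISIT*, 2011.

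[9] A. Jafari and S. Khazaei, "Partial secret sharing schemes," *IEEE Trans. Inform. Theory*, vol. 69, 2023.

[10] A. Beimel and Y. Ishai, "On the power of nonlinear secret-sharing," *SIAM J. Discrete Math.*, vol. 19, 2005.

[11] V. Vaikuntanathan and P. N. Vasudevan, "Secret sharing and statistical zero knowledge," in *Proc. ASIACRYPT*, 2015.

[12] W.-A. Jackson and K. M. Martin, "Geometric secret sharing schemes and their duals," *Des. Codes Cryptogr.*, vol. 4, 1994.

[13] L. Csirmaz, "Secret sharing and duality," *J. Math. Cryptol.*, vol. 15, 2021.

[14] T. Kaced, "Information inequalities are not closed under polymatroid duality," *IEEE Trans. Inform. Theory*, vol. 64, 2018.

[15] I. Csiszár, "Almost independence and secrecy capacity," *Probl. Inform. Transm.*, vol. 32, 1996.

[16] N. Alon, O. Goldreich, and Y. Mansour, "Almost $k$-wise independence versus $k$-wise independence," *Inform. Process. Lett.*, vol. 88, 2003.

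[17] B. Efron and C. Stein, "The jackknife estimate of variance," *Ann. Statist.*, vol. 9, 1981.

[18] E. F. Brickell and D. M. Davenport, "On the classification of ideal secret sharing schemes," *J. Cryptology*, vol. 4, 1991.
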